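\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,dsfont}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\1}{\mathds 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\HS}{\mathfrak S_2}
\newcommand{\eF}{\epsilon_{\rm F}}
\newcommand{\tr}{{\rm Tr}\,}
\newcommand{\trv}{\underline{\rm Tr}\,}
\newcommand{\dist}{{\rm dist}}
\newcommand{\nv}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \textit{#2}}

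\title{Anderson localization at the Fermi level\\ in mean-field models for disordered crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask whether the ground state of a disordered crystal, described by a mean-field model in the continuum, can be an Anderson insulator. The answer depends on the exchange term. For the Hartree-Fock model with random nuclear charges and Yukawa forces in dimension $d\le3$, we prove that all ground states are localized at the Fermi level when the electronic density is low, or when the nuclei are far apart. The interaction may be arbitrarily strong and the disorder arbitrarily weak, and neither a spectral gap nor uniqueness is required. For the reduced Hartree-Fock model, with Yukawa or Coulomb forces and any bounded stationary distribution of nuclei, we prove on the contrary that the fractional moment criterion for localization fails at the Fermi level, for almost every density.
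\end{abstract}

\tableofcontents

\section{Introduction}

A solid can fail to conduct for two different reasons. In a band insulator, the Fermi level $\eF$ lies in a gap of the spectrum. In an Anderson insulator, there are states at the Fermi level but the disorder traps them~\cite{Anderson}. The second mechanism is well understood for independent electrons. Much less is known for a positive density of interacting electrons.

\medskip

Independent electrons are described by a random Schr\"odinger operator $h=-\frac12\Delta+V_\omega-\eF$. Localization can be proved for such operators by multiscale analysis~\cite{FS,vDK,GK} or by the fractional moment method~\cite{AM,AENSS}. A standard way to express it at the Fermi level is the bound
\begin{equation}\label{eq:FM}
\sup_{\eta\neq0}\;\EE\,\big\|\1_x(h-i\eta)^{-1}\1_y\big\|^s\le F(x-y),\qquad 0<s<1,
\end{equation}
where $\1_x$ is the characteristic function of the unit cube centered at $x$ and $F$ decays rapidly. It implies that the density matrix $\1_{(-\infty,0)}(h)$ decays away from the diagonal, which is the signature of an insulator~\cite{AG}. For interacting particles, localization is known when their number is fixed~\cite{AW,CS}, and there are results at positive density for special one-dimensional models~\cite{KV,Mastropietro}.

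Mean-field theory lies in between. In~\cite{CLL}, Canc\`es, Lahbabi and Lewin constructed the ground state of the reduced Hartree-Fock (rHF) model for a stationary distribution of nuclei. For Yukawa forces they showed that it fills the spectrum of a self-consistent random Schr\"odinger operator. They proposed this model as a framework for Anderson localization in interacting crystals, and left the localization properties of the operator open. The difficulty is that its potential is a nonlinear and nonlocal function of the disorder, so that both the Wegner estimate~\cite{Wegner} and the independence of distant regions are lost.

Later works have dealt with situations in which this function can be controlled perturbatively. Lahbabi~\cite{Lahbabi} studied its locality in band insulators, and Chenn and Zhang~\cite{CZ} constructed solutions for a small random background. Ducatez~\cite{Ducatez} proved localization for a lattice Hartree-Fock model with a weak interaction and the Fermi level in a gap. Matos and Schenker~\cite{MS} and Matos~\cite{Matos} proved it on the lattice, for weak interactions at positive temperature.

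\medskip

The purpose of this article is to decide whether~\eqref{eq:FM} can hold for mean-field models in the continuum, at zero temperature, without a gap and without any smallness of the interaction. We obtain opposite answers with and without the exchange term.

In Sections~\ref{sec:HF} and~\ref{sec:loc} we consider the \emph{Hartree-Fock} model, with i.i.d.\ nuclear charges and Yukawa forces of arbitrary strength. Theorem~\ref{thm:loc} states that~\eqref{eq:FM} holds for every ground state, uniformly in the volume, in two regimes: at low electronic density, and for widely spaced nuclei. The density matrix then decays like a stretched exponential.

In Section~\ref{sec:rHF} we turn to the \emph{reduced} model of~\cite{CLL}. Theorem~\ref{thm:rHF} states that, for almost every density,~\eqref{eq:FM} is false as soon as $s>d/(d+2)$. This holds for Yukawa and Coulomb forces and for every bounded stationary distribution of nuclei, however disordered. It includes the case $d=1$, in which independent electrons in an i.i.d.\ potential are localized at all energies. The rHF model is therefore generically not an Anderson insulator in the usual sense.

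\medskip

Both results come from the convexity or concavity of the energy in a parameter. In Hartree-Fock theory an electron does not repel itself~\cite{Lieb,BLLS}. An orbital close to the Fermi level can then be filled or emptied at almost no cost, and this produces a kink in the energy as a function of the nuclear charges. A concave function with bounded gradient has few kinks. In Theorem~\ref{thm:Wegner} we use this to bound the probability that $N$ distant balls are all resonant by the $N$th power of a small number. This one estimate replaces both the Wegner estimate and independence, and it needs no information on how the ground state depends on the disorder. The use of convexity in the disorder goes back to Aizenman and Wehr~\cite{AWehr}, see also~\cite{DHP}. Our multiscale analysis follows the pattern of~\cite{vDK,GK}, with the induction unfolded along binary trees as is done in dependent percolation~\cite{Sznitman}.

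In the reduced model an electron does repel itself, and the density responds continuously to a change of the nuclei. We show that rare localized levels cannot produce such a response. This is a rigorous form of what chemists call the delocalization error of convex density functionals~\cite{MCY}.

\medskip

Three limitations should be kept in mind. Theorem~\ref{thm:loc} does not cover Coulomb forces. It concerns the Fermi level only, and we do not prove that the spectrum is pure point around it. Finally, Theorem~\ref{thm:rHF} does not say that the spectrum is continuous: the failure of~\eqref{eq:FM} may be due to slow spatial decay or to an accumulation of states at the Fermi level.

\section{Hartree-Fock ground states in disordered crystals}\label{sec:HF}

Throughout the paper $d\in\{1,2,3\}$ and the electrons are spinless. We denote by $Q=[-1/2,1/2)^d$ the unit cube, by $\1_x$ the characteristic function of $Q+x$ for $x\in\Z^d$, and by $B(x,L)$ the open Euclidean ball. The symbol $\|\cdot\|$ stands for the $L^2$ norm or the operator norm, and $\HS$ for the Hilbert-Schmidt class.

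\subsection{Presentation of the model}

Let $m>0$ and let $Y_m$ be the Yukawa kernel, that is, the decaying solution of $(-\Delta+m^2)Y_m=|S^{d-1}|\,\delta_0$. It is positive, belongs to $L^1\cap L^2$, and is $O(e^{-m|x|})$ at infinity. The nuclear density is
$$\mu(\omega,x)=\sum_{k\in\ell\Z^d}q_k(\omega)\,\chi(x-k).$$
Here $\ell\ge1$ is the lattice spacing, and $\chi\ge0$ is bounded and compactly supported with $\int\chi=1$. The charges $q_k$ are i.i.d., and their law has a bounded density with compact support in $(0,\infty)$. We call $q_+$ the maximum of this support and we set $u_k=Y_m*\chi(\cdot-k)$.

The electrons are confined to a bounded open set $\Lambda\subset\R^d$, with Dirichlet boundary conditions, and functions on $\Lambda$ are extended by zero. We fix a Fermi level $\eF<0$ and define
$$h_0=-\frac12\Delta-\sum_kq_ku_k-\eF\qquad\text{on }L^2(\Lambda).$$
The electrons repel each other through $w=\lambda Y_m$, where $\lambda\ge0$ is arbitrary. The Hartree-Fock energy is
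\begin{equation}\label{eq:HF}
\boxed{\cE(\gamma)=\tr(h_0\gamma)+\frac12\cW(\gamma,\gamma),}
\end{equation}
where
$$\cW(A,A')=\iint w(x-y)\big(A(x,x)A'(y,y)-A(x,y)A'(y,x)\big)\,dx\,dy.$$
A \emph{ground state} is a minimizer of $\cE$ among the operators $0\le\gamma\le1$ with finite kinetic energy. Since $\Lambda$ is bounded, ground states exist by the usual compactness argument~\cite{LS,Lieb}. They need not be unique, and we fix \emph{any} measurable choice $\omega\mapsto\gamma$. Its density is denoted by $\rho$.

The mean-field operator is
$$\boxed{h=h_0+w*\rho-K,\qquad K(x,y)=w(x-y)\gamma(x,y),}$$
and we have
\begin{equation}\label{eq:expand}
\cE(\gamma+A)=\cE(\gamma)+\tr(hA)+\frac12\cW(A,A).
\end{equation}
Minimality then gives the self-consistent equation
\begin{equation}\label{eq:SCF}
\1_{(-\infty,0)}(h)\le\gamma\le\1_{(-\infty,0]}(h).
\end{equation}
The role of the exchange term is summarized by the identity
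\begin{equation}\label{eq:wedge}
\cW\big(|f\rangle\langle f|,|g\rangle\langle g|\big)=\frac12\iint w(x-y)\,|f(x)g(y)-f(y)g(x)|^2\,dx\,dy.
\end{equation}
This quantity is non-negative and it vanishes for $f=g$. Together with $|\gamma(x,y)|^2\le\rho(x)\rho(y)$, it shows that
\begin{equation}\label{eq:order}
h_0\le h\le h_0+2\,w*\rho.
\end{equation}
As $\sqrt\rho\in H^1$, the function $w*\rho$ is bounded. Hence $h$ is a bounded perturbation of the Dirichlet Laplacian, with the same domain $D(h)$, and $\gamma$ has finite rank.

In Sections~\ref{sec:HF} and~\ref{sec:loc}, the constants $C,c>0$ may depend on $d,m,\lambda,\chi$, on the law of the charges and, locally uniformly, on $\eF<0$. They never depend on $\Lambda$, $\omega$ or the choice of $\gamma$. They do not depend on $\ell$ unless we say so.

\subsection{Uniform bounds}

\begin{lemma}[Bound on the density]\label{lem:rho}
We have $\|\rho\|_{L^\infty}\le C$.
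\end{lemma}

\begin{proof}
Let $T=-\frac12\Delta+w*\rho$ and $b=1+\|\sum_kq_ku_k+\eF\|_{L^\infty}+\|K\|$. Then $\|h-T\|\le b$ and $h\ge-b$. By~\eqref{eq:SCF} we have $\|h\sqrt\gamma\|\le b$, hence $\|(T+b)\sqrt\gamma\|\le3b$, that is, $\gamma\le9b^2(T+b)^{-2}$. Since $w*\rho\ge0$, the kernel of $(T+b)^{-1}$ is dominated by that of $(-\frac12\Delta+b)^{-1}$ on $\R^d$. This gives $\|\rho\|_{L^\infty}\le Cb^{d/2}$.

On the other hand $\int|\gamma(x,y)|^2dy\le\rho(x)$, so that $\|K\|\le\|w\|\,\|\rho\|_{L^\infty}^{1/2}$ by Schur's test. Therefore $\|\rho\|_{L^\infty}\le C(1+\|\rho\|_{L^\infty}^{d/4})$, and $d/4<1$.
\end{proof}

It follows that
\begin{equation}\label{eq:structure}
h=-\frac12\Delta+W-K,\qquad\|W\|_{L^\infty}\le C,\qquad|K(x,y)|\le C\,Y_m(x-y).
\end{equation}
We set $\kappa=\min(1,m/2)$. We will often use that a kernel dominated by $Y_m(x-y)(1+|x-y|)e^{\kappa|x-y|}$ defines an operator of norm at most $C$.

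\subsection{A Wegner estimate at the Fermi level}

\begin{definition}[Resonant balls]
A ball $B$ is \emph{$\epsilon$-resonant} if there exists $\psi\in D(h)$, vanishing outside of $B$, such that $\|\psi\|=1$ and $\|h\psi\|<\epsilon$.
\end{definition}

This property depends on all the charges of the crystal. The following theorem shows that distant balls nevertheless behave, as far as upper bounds are concerned, as if they were independent.

\begin{theorem}[Wegner estimate for many balls]\label{thm:Wegner}
There exist $L_*$ and $C$ with the following property. Let $L\ge L_*$ and $e^{-\kappa L}\le\epsilon\le|\eF|/2$. Let $x_1,\dots,x_N$ be any number of points at mutual distances at least $8L$. Then
\begin{equation}\label{eq:Wegner}
\PP\big(B(x_i,L)\text{ is $\epsilon$-resonant for all }i\big)\le\Big(C\,(1+L/\ell)^{3d}\,\epsilon\Big)^N.
\end{equation}
\end{theorem}

\begin{proof}
We write $B_i=B(x_i,L)$ and $\mathcal N=(1+4L/\ell)^d$, which bounds the number of nuclei in a ball of radius $2L$. In the first three steps we fix $\omega$ in the event~\eqref{eq:Wegner} and we call $\psi_1,\dots,\psi_N$ the corresponding functions. They are orthonormal.

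\step{1}{For each $i$ there is a nucleus $k_i\in B(x_i,2L)$ such that
\begin{equation}\label{eq:overlap}
\int u_{k_i}|\psi_i|^2>\beta:=c/\mathcal N.
\end{equation}}
Indeed, by~\eqref{eq:order},
$$\frac{|\eF|}2\ge\langle\psi_i,h_0\psi_i\rangle\ge|\eF|-q_+\sum_k\int u_k|\psi_i|^2,$$
and the nuclei outside of $B(x_i,2L)$ contribute at most $Ce^{-\kappa L}$ to the sum. We also note that, by the separation of the balls and for $L_*$ large enough,
\begin{equation}\label{eq:far}
\sum_{j\ne i}\Big(\sup_{B_j}u_{k_i}+\sup_{x\in B_i,\,y\in B_j}w(x-y)\Big)\le Ce^{-\kappa L}\le\frac\beta2.
\end{equation}

\step{2}{The occupation numbers of the $\psi_i$ can be prescribed at a cost $CN\epsilon$.}
Let $p_i=|\psi_i\rangle\langle\psi_i|$ and $p=\sum_ip_i$. For $\theta\in[0,1]^N$ we consider the state
$$\gamma_\theta=(1-p)\gamma(1-p)+\sum_i\theta_ip_i,\qquad0\le\gamma_\theta\le1.$$
We have $\gamma_\theta-\gamma=pS+S^*p$ with $S=-\gamma+\frac12\gamma p+\frac12\sum_i\theta_ip_i$. Setting $\sigma_i=S^*\psi_i$, we obtain
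$$\gamma_\theta-\gamma=\sum_iA_i,\qquad A_i=|\psi_i\rangle\langle\sigma_i|+|\sigma_i\rangle\langle\psi_i|,\qquad\|\sigma_i\|\le2.$$
We estimate the terms of~\eqref{eq:expand}. First, $|\tr(hA_i)|\le4\epsilon$. Next, $A_i=|f_+\rangle\langle f_+|-|f_-\rangle\langle f_-|$ with $f_\pm=(\psi_i\pm\sigma_i)/\sqrt2$, so that~\eqref{eq:wedge} gives
\begin{equation}\label{eq:noself}
\cW(A_i,A_i)=-2\,\cW\big(|f_+\rangle\langle f_+|,|f_-\rangle\langle f_-|\big)\le0.
\end{equation}
Finally, let $i\ne j$. The function $A_i(x,x)$ vanishes outside of $B_i$ and its $L^1$ norm is at most $4$. In the product $A_i(x,y)A_j(y,x)$, two of the four terms vanish because $\psi_i\overline{\psi_j}=0$. In the other two, one variable lies in $B_i$ and the other in $B_j$. Hence $|\cW(A_i,A_j)|\le C\sup_{x\in B_i,y\in B_j}w(x-y)$. Using~\eqref{eq:far} and $e^{-\kappa L}\le\epsilon$, we conclude that
\begin{equation}\label{eq:cube}
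\cE(\gamma_\theta)\le\cE(\gamma)+C_1N\epsilon\qquad\text{for all }\theta\in[0,1]^N.
\end{equation}

\step{3}{The slopes of these states fill a cube.}
Define $g(\theta)\in\R^N$ by $g_i(\theta)=\int u_{k_i}\rho_{\gamma_\theta}$, and let $g^*=g(\frac12,\dots,\frac12)$. By Lemma~\ref{lem:rho},~\eqref{eq:far} and the properties of $A_j(x,x)$, we have $g^*\in[0,C]^N$. The map $g$ is affine, with matrix $M_{ij}=\int u_{k_i}|\psi_j|^2$. By~\eqref{eq:overlap} and~\eqref{eq:far}, $M_{ii}-\sum_{j\ne i}M_{ij}\ge\beta/2$, so the norm of $M^{-1}$ on $\ell^\infty$ is at most $2/\beta$. Therefore
\begin{equation}\label{eq:slopes}
g\big([0,1]^N\big)\supset g^*+[-r,r]^N,\qquad r=\beta/4.
\end{equation}

\step{4}{Conclusion.}
There are at most $\mathcal N^N$ possibilities for $(k_1,\dots,k_N)$. We fix one of them and consider the event that resonant functions satisfying~\eqref{eq:overlap} exist. It is measurable, since the $\psi_i$ may be taken in countable dense sets. We freeze all the charges except $t=(q_{k_1},\dots,q_{k_N})$, and we denote by $e(t)$ the ground state energy.

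When $t$ is replaced by $t'$, the energy of $\gamma_\theta$ changes by $-g(\theta)\cdot(t'-t)$. If $t$ belongs to the event,~\eqref{eq:cube} and~\eqref{eq:slopes} thus imply
$$e(t')\le e(t)+C_1N\epsilon-g^*(t)\cdot(t'-t)-r\,|t'-t|_1\qquad\text{for all }t'.$$
Assume that $t'$ also belongs to the event and that $|g^*(t)-g^*(t')|_\infty\le r$. Adding this inequality to the one with $t$ and $t'$ exchanged, we find
$$|t'-t|_1\le2C_1N\epsilon/r.$$
The set $[0,C]^N$ is covered by $(C/r)^N$ cubes of side $r$. The event is therefore contained in $(C/r)^N$ balls of $\ell^1$ with radius $2C_1N\epsilon/r$. Each of them has volume
$$\frac{(4C_1N\epsilon/r)^N}{N!}\le\left(\frac{C\epsilon}r\right)^N.$$
The charges are independent with a bounded density, so the total probability is at most $(C\mathcal N\epsilon/r^2)^N$. This is~\eqref{eq:Wegner}.
\end{proof}

Without the exchange term, the left side of~\eqref{eq:noself} would be a positive self-energy. Section~\ref{sec:rHF} shows that this obstruction is real.

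\section{Localization in the Hartree-Fock model}\label{sec:loc}

\subsection{Statement of the result}

Let $E_0<0$ be the bottom of the spectrum of the periodic operator $-\frac12\Delta-q_+\sum_ku_k$ on $\R^d$. There are no electrons when $\eF<E_0$. We write $G(z)=(h-z)^{-1}$.

\begin{theorem}[Localization of Hartree-Fock ground states]\label{thm:loc}
Let $d\le3$, $m>0$ and $\lambda\ge0$. Assume that we are in one of the following two cases.
\begin{enumerate}
\item[(i)] \emph{Low density:} $\ell\ge1$ is arbitrary, and $\eF>E_0$ is close enough to $E_0$.
\item[(ii)] \emph{Distant nuclei:} $\eF<0$ is arbitrary, and $\ell$ is large enough.
\end{enumerate}
Then $h$ is almost surely invertible. For every $s\in(0,1)$ there exist $C,c>0$ such that, for all $x,y\in\Z^d$,
\begin{equation}\label{eq:loc1}
\boxed{\EE\Big(\sup_{\eta\in\R}\|\1_y\,G(i\eta)\,\1_x\|^s\Big)\le Ce^{-c|x-y|^{1/15}}}
\end{equation}
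and
\begin{equation}\label{eq:loc2}
\EE\,\|\1_y\,\gamma\,\1_x\|_{\HS}^2\le Ce^{-c|x-y|^{1/15}}.
\end{equation}
The thresholds in {\rm(i)} and {\rm(ii)} and the constants $C,c$ depend on the parameters of the model, but neither on $\Lambda$ nor on the choice of the ground states.
\end{theorem}

We have not tried to optimize the exponent $1/15$. By lower semi-continuity,~\eqref{eq:loc2} passes to any weak limit of the ground states as $\Lambda$ increases to $\R^d$. The next statement, proved in the Appendix, shows that the theorem is not about an empty system or a band insulator.

\begin{proposition}[Positive density and absence of a gap]\label{prop:nogap}
Assume that the support of the law of the charges is an interval, and let $\eF>E_0$ be close enough to $E_0$. For every $\epsilon>0$ there exist $R,c>0$, independent of $\Lambda$, such that
$$\EE\int e^{-\kappa|y-x|}\rho(y)\,dy\ge c\qquad\text{and}\qquad\PP\big(B(x,R)\text{ is $\epsilon$-resonant}\big)\ge c$$
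whenever $B(x,4R)\subset\Lambda$.
\end{proposition}

To prove Theorem~\ref{thm:loc}, we first establish deterministic estimates for operators of the form~\eqref{eq:structure}. We then combine them with Theorem~\ref{thm:Wegner}.

\subsection{Regular balls}

Because $K$ is nonlocal, it is convenient to work with weighted inequalities for $h$ itself rather than with restrictions of $h$ to boxes. For a real Lipschitz function $\phi$ and a set $A$, we put
$$\|v\|_{\phi,A}=\|\1_Ae^\phi v\|+\|\1_Ae^\phi\nabla v\|,\qquad\|v\|_\phi=\|v\|_{\phi,\R^d}.$$
In the rest of this section, $z\in i\R$. If $\phi$ is $\kappa$-Lipschitz and $v\in D(h)$, then~\eqref{eq:structure} gives
$${\rm Re}\,\langle e^{2\phi}v,(h-z)v\rangle\ge\frac14\|e^\phi\nabla v\|^2-C\|e^\phi v\|^2,$$
and consequently
\begin{equation}\label{eq:energy}
\|v\|_\phi\le C\big(\|e^\phi v\|+\|e^\phi(h-z)v\|\big).
\end{equation}
We also note that $\|(h-z)v\|\ge\|hv\|$.

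\begin{definition}[Regular balls]
Let $0<\alpha\le\kappa$ and $M\ge1$. A ball $B$ is \emph{$(\alpha,M)$-regular} if
$$\|v\|_\phi\le M\,\|e^\phi(h-z)v\|$$
for all $z\in i\R$, all $\alpha$-Lipschitz $\phi$ and all $v\in D(h)$ vanishing outside of $B$.
\end{definition}

\begin{lemma}[Combes-Thomas estimate]\label{lem:CT}
There exist $c_0,C_0>0$ such that, for $0<\epsilon\le1$, any ball which is not $\epsilon$-resonant is $(c_0\epsilon,C_0/\epsilon)$-regular.
\end{lemma}

\begin{proof}
This is the argument of~\cite{CT}. Mollifying $\phi$ at scale one changes it by at most $1$, so we may assume that it is smooth, with $|\nabla\phi|\le\alpha$ and $|\Delta\phi|\le C\alpha$. By~\eqref{eq:structure} we then have $\|[h,e^\phi]v\|\le C\alpha\|v\|_\phi$. Since the ball is not resonant,
$$\epsilon\|e^\phi v\|\le\|(h-z)e^\phi v\|\le\|e^\phi(h-z)v\|+C\alpha\|v\|_\phi.$$
We insert this in~\eqref{eq:energy}, and absorb the last term by taking $\alpha=c_0\epsilon$.
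\end{proof}

\begin{lemma}[Interior estimate]\label{lem:interior}
Assume that $B(y,L)$ is $(\alpha,M)$-regular, with $L\ge1$. For all $v\in D(h)$ and all $(\alpha/2)$-Lipschitz $\phi$, we have
$$\|v\|_{\phi,B(y,L/4)}\le M\|e^\phi(h-z)v\|+CMe^{-\alpha L/8}\|v\|_\phi.$$
\end{lemma}

\begin{proof}
Let $0\le\xi\le1$ be a smooth function, equal to $1$ on $B(y,L/2)$ and supported in $B(y,L)$, whose first two derivatives are bounded by $C$. We apply the regularity to $\xi v$, with the weight
$$\phi'=\phi-\frac\alpha2\dist\big(\cdot,B(y,L/4)\big).$$
It suffices to show that $\|e^{\phi'}[h,\xi]v\|\le Ce^{-\alpha L/8}\|v\|_\phi$. The commutator with the Laplacian is supported where $\phi'\le\phi-\alpha L/8$. The kernel of $[K,\xi]$ vanishes at $(x,x')$ unless $x$ or $x'$ lies outside of $B(y,L/2)$. In this case $\dist(x,B(y,L/4))\ge L/4-|x-x'|$, hence $\phi'(x)-\phi(x')\le\alpha|x-x'|-\alpha L/8$. The claim follows from~\eqref{eq:structure}.
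\end{proof}

We now fix the scales. Given a large number $L_0$, we set $\epsilon_0=L_0^{-1/2}$, $\alpha_0=c_0\epsilon_0$ and
$$L_j=16000^jL_0,\quad\alpha_j=2000^{-j}\alpha_0,\quad a_j=\alpha_jL_j=8^jc_0L_0^{1/2},\quad M_j=e^{a_j/40},\quad\epsilon_{j+1}=e^{-a_j/40}.$$
Let $\cG_j=(L_j/4)\Z^d$. For $L_0\ge30$, every unit cube is contained in a ball $B(y,L_j/4)$ with $y\in\cG_j$. We say that $y\in\cG_j$ is \emph{$j$-good} if $B(y,L_j)$ is $(\alpha_j,M_j)$-regular, and \emph{$j$-bad} otherwise. We say that it is \emph{$j$-resonant} if $B(y,L_j)$ is $\epsilon_j$-resonant. The \emph{children} of $x\in\cG_{j+1}$ are the points of $\cG_j\cap B(x,2L_{j+1})$. A ball of radius $2L_{j+1}$ contains at most $J$ points of $\cG_j$, where $J$ depends only on $d$.

\begin{lemma}[From one scale to the next]\label{lem:step}
Let $L_0$ be large enough. A $0$-bad point is $0$-resonant. A $(j+1)$-bad point is $(j+1)$-resonant, or it has two $j$-bad children at a distance larger than $14L_j$.
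\end{lemma}

\begin{proof}
The first claim follows from Lemma~\ref{lem:CT}, since $C_0/\epsilon_0\le M_0$ for $L_0$ large. For the second one we write $L,\alpha,a,M$ for the parameters at level $j$, and $\alpha'=\alpha/2000$. Assume that $x\in\cG_{j+1}$ is not resonant and that its bad children all lie within a distance $14L$ of a point $y_*$. We show that $x$ is good.

Let $v$ vanish outside of $B(x,L_{j+1})$ and let $f=(h-z)v$. Let $\phi$ be $\alpha'$-Lipschitz, normalized by $\phi(y_*)=0$. Outside of $B_*=B(y_*,15L)$, the ball $B(x,L_{j+1})$ is covered by at most $J$ balls $B(y,L/4)$ centered at good children. Lemma~\ref{lem:interior} gives
\begin{equation}\label{eq:outside}
\|v\|_{\phi,B_*^c}\le CM\big(\|e^\phi f\|+e^{-a/8}\|v\|_\phi\big).
\end{equation}

To estimate $v$ on $B_*$, we take a cut-off function $\xi$ equal to $1$ on $B(y_*,16L)$ and supported in $B(y_*,17L)$. On its support, $|\phi|\le17\alpha'L$. Since $x$ is not resonant,
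$$\epsilon_{j+1}\|\xi v\|\le\|\xi f\|+\|[h,\xi]v\|.$$
The commutator with the Laplacian is supported in $B_*^c$. The kernel of $[K,\xi]e^{-\phi}$ at $(x',x'')$ vanishes unless one of the two points belongs to the support of $\xi$, so it is bounded by
$$C\,Y_m(x'-x'')\,e^{17\alpha'L+\alpha'|x'-x''|}.$$
For $x''\in B_*$ it vanishes in addition unless $|x'-x''|\ge L$, and then $e^{\alpha'|x'-x''|}\le e^{-a/2}e^{\kappa|x'-x''|}$. We obtain
$$\|\1_{B_*}e^\phi v\|\le C\epsilon_{j+1}^{-1}e^{34\alpha'L}\big(\|e^\phi f\|+\|v\|_{\phi,B_*^c}+e^{-a/2}\|v\|_\phi\big).$$
Each of the numbers $M$, $\epsilon_{j+1}^{-1}$ and $e^{34\alpha'L}$ is at most $e^{a/40}$. Together with~\eqref{eq:outside} and~\eqref{eq:energy}, this yields
$$\|v\|_\phi\le Ce^{3a/40}\big(\|e^\phi f\|+e^{-a/8}\|v\|_\phi\big).$$
For $L_0$ large we have $Ce^{3a/40}\le\frac12e^{a/10}$. Hence $\|v\|_\phi\le e^{a/10}\|e^\phi f\|\le M_{j+1}\|e^\phi f\|$.
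\end{proof}

\subsection{Multiscale analysis}

We set $\delta=(4J^2)^{-1}$, a number which depends only on $d$.

\begin{lemma}[Probability of resonances]\label{lem:reso}
In each of the two cases of Theorem~\ref{thm:loc}, one can take $L_0$ arbitrarily large, and then choose the threshold on $\eF-E_0$ or on $\ell$, so that the following holds. For all $j\ge0$, any $N$ points of $\cG_j$ at mutual distances at least $8L_j$ are all $j$-resonant with probability at most $\delta^{2\cdot4^jN}$.
\end{lemma}

\begin{proof}
For $j\ge1$ we use Theorem~\ref{thm:Wegner}. When $L_0$ is large, we have for all $j\geq1$
$$C(1+L_j)^{3d}\exp\big(-8^{j-1}c_0L_0^{1/2}/40\big)\le\delta^{2\cdot4^j}.$$
For $j=0$ in case (ii), we require $\ell\ge L_0$. Theorem~\ref{thm:Wegner} then gives the bound $(CL_0^{-1/2})^N\le\delta^{2N}$.

For $j=0$ in case (i), we use~\eqref{eq:order} and a standard Lifshitz tail argument (see, e.g.,~\cite{KSS}). Here $\ell$ is fixed, the constants may depend on it, and $\eF\in[E_0,E_0/2]$. Let $\Phi$ be the positive periodic ground state associated with $E_0$. For $\psi=\Phi g\in H^1_0(\Lambda)$ we have
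\begin{equation}\label{eq:gs}
\langle\psi,(h_0+\eF-E_0)\psi\rangle=\int\Phi^2\Big(\frac12|\nabla g|^2+\sum_k(q_+-q_k)u_k|g|^2\Big).
\end{equation}
Choose $q'<q_+$ such that $\varpi=\PP(q_0\le q')>0$. We tile $\R^d$ by blocks made of $b^d$ lattice cells, with $b=\lceil L_0^{1/5}\rceil$. A block is called typical if $q_k\le q'$ in a proportion at least $\varpi/2$ of its cells. This fails with probability at most $e^{-cb^d}$. On the union $A$ of these cells, the potential in~\eqref{eq:gs} is at least $c$. On a typical block, the Poincar\'e inequality gives
$$\int_{\rm block}|g|^2\le Cb^2\int_{\rm block}|\nabla g|^2+C\int_A|g|^2.$$
If all the blocks meeting $B(y,L_0)$ are typical and $\psi$ vanishes outside of this ball, we deduce that
$$\langle\psi,h\psi\rangle\ge\langle\psi,h_0\psi\rangle\ge\big(cb^{-2}-(\eF-E_0)\big)\|\psi\|^2\ge\epsilon_0\|\psi\|^2,$$
provided $L_0$ is large and $\eF-E_0\le\epsilon_0$. A $0$-resonant ball must therefore meet an atypical block. For well separated balls these events are independent, and each has probability at most $CL_0^de^{-cb^d}\le\delta^2$.
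\end{proof}

\begin{proposition}[Probability of bad points]\label{prop:MSA}
With the choices of Lemma~\ref{lem:reso}, a point of $\cG_n$ is $n$-bad with probability at most $2^{-2^n}$.
\end{proposition}

\begin{proof}
We apply Lemma~\ref{lem:step} repeatedly. It shows that an $n$-bad point is the root of a binary tree in which every leaf of level $j$ is $j$-resonant, and every other vertex of level $j+1$ has two of its children as successors, at a distance larger than $14L_j$. The number $T_n$ of such trees with a given root satisfies $T_0=1$ and $T_{n+1}\le1+J^2T_n^2$. Hence $T_n\le(2J^2)^{2^n-1}$.

Fix one of these trees and let $N_j$ be its number of leaves of level $j$. The descendants of a vertex of level $i$ stay within a distance $3L_i$ of it. Two distinct leaves of level $j$ are therefore at a distance at least $8L_j$. Moreover $\sum_j2^jN_j=2^n$, so there is a level $j$ for which $2^jN_j\ge2^{n-j-1}$, that is, $2\cdot4^jN_j\ge2^n$. By Lemma~\ref{lem:reso}, the leaves of this level are all resonant with probability at most $\delta^{2^n}$. It remains to sum over the trees and to note that $2J^2\delta=1/2$.
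\end{proof}

\subsection{Decay of the Green function and of the density matrix}

\begin{proof}[Proof of Theorem~\ref{thm:loc}]
Fix $x\in\Z^d$. Let $\Omega_n$ be the event that, for every $j\ge n$, all the points of $\cG_j\cap B(x,2L_{j+1})$ are $j$-good. By Proposition~\ref{prop:MSA},
\begin{equation}\label{eq:Omega}
\PP(\Omega_n^c)\le2J\,2^{-2^n}.
\end{equation}
On $\Omega_n$, the set $\Lambda$ is contained in a regular ball, so $h$ is invertible. This is thus true almost surely.

\step{1}{On $\Omega_n$ we have, for all $y\in\Z^d$ and $z\in i\R$,
\begin{equation}\label{eq:decay}
\|\1_yG(z)\1_x\|\le\exp\big(a_n-|x-y|^{1/5}\big).
\end{equation}}
Since $16000^{1/5}<8$, we may assume that $L_j^{1/5}\le a_j/100$ for all $j$. Then
\begin{equation}\label{eq:concave}
r^{1/5}\le\frac{a_j+\alpha_jr}{100}\qquad\text{for all }r\ge0.
\end{equation}
Let $\psi=G(z)f$ with $f=\1_xf$ and $\|f\|\le1$. As $\Lambda$ is bounded, the maximum
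$$\Theta=\max_{y\in\Z^d}e^{|y-x|^{1/5}}\|\1_y\psi\|$$
is attained at some $y$. Let $j\ge n$ be the smallest integer such that $|y-x|\le L_{j+1}$. The cube $Q+y$ is contained in a ball of radius $L_j/4$ centered at a $j$-good point. We use Lemma~\ref{lem:interior} and~\eqref{eq:energy} with $\phi=-\frac{\alpha_j}2|\cdot-y|$, and get
$$\|\1_y\psi\|\le CM_j\Big(e^{-\alpha_j|y-x|/2}+e^{-a_j/8}\sum_{y'\in\Z^d}e^{-\alpha_j|y-y'|/2}\|\1_{y'}\psi\|\Big).$$
We multiply by $e^{|y-x|^{1/5}}$ and use the subadditivity of $r^{1/5}$ together with~\eqref{eq:concave}. This gives
$$\Theta\le Ce^{a_j/20-\alpha_j|y-x|/4}+CL_j^d\,e^{a_j/20-a_j/8}\,\Theta.$$
For $L_0$ large, the last term is at most $\Theta/2$. Either $j=n$ or $|y-x|>L_j$, so the first term is at most $Ce^{a_n/20}$. Hence $\Theta\le e^{a_n}$, which is~\eqref{eq:decay}. From now on $L_0$ is fixed and the constants may depend on it.

\step{2}{The variable $X=\|h^{-1}\1_x\|$ satisfies $\EE(X^s)\le C_s$ for all $s<1$.}
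Let $t$ be large, let $n$ be the smallest integer with $2^{2^n}\ge t$, and let $R=(\log t)^{16}$. Then $a_n\le C(\log t)^3$. Assume that $\Omega_n$ occurs and that $X>t$. There is $f=\1_xf$ of norm one such that $\psi=h^{-1}f$ satisfies $\|\psi\|>t$. By~\eqref{eq:decay},
$$\|\1_{B(x,R/4)^c}\psi\|\le1\qquad\text{and}\qquad e^{-\kappa R/4}\|\psi\|\le1.$$
Let $\xi$ be a cut-off function equal to $1$ on $B(x,R/2)$ and supported in $B(x,R)$, and let $\phi=-\kappa\,\dist(\cdot,B(x,R/2)^c)$. As in the proof of Lemma~\ref{lem:interior}, we have $\|[h,\xi]\psi\|\le C\|\psi\|_\phi$. By~\eqref{eq:energy}, this is at most $C(\|e^\phi\psi\|+1)\le C$. Thus $\|h\xi\psi\|\le C$ while $\|\xi\psi\|\ge t-1$, and $B(x,R)$ is $(C/t)$-resonant. Theorem~\ref{thm:Wegner} with $N=1$ and~\eqref{eq:Omega} give
$$\PP(X>t)\le C\,t^{-1}(\log t)^{48d}.$$

\step{3}{Proof of~\eqref{eq:loc1}.}
Let $\Gamma=\sup_\eta\|\1_yG(i\eta)\1_x\|$. We have $\Gamma\le X$, so we only need to consider large distances $|x-y|$. Let $n$ be the largest integer with $a_n\le|x-y|^{1/5}/2$. Then $2^n\ge c|x-y|^{1/15}$. For $s<s'<1$,~\eqref{eq:decay} and H\"older's inequality yield
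$$\EE(\Gamma^s)\le e^{-s|x-y|^{1/5}/2}+\EE(X^{s'})^{s/s'}\,\PP(\Omega_n^c)^{1-s/s'}.$$
We conclude by~\eqref{eq:Omega} and Step 2.

\step{4}{Proof of~\eqref{eq:loc2}.}
The trace norm of $\1_y\gamma\1_x$ is at most $\|\rho\|_{L^\infty}\le C$. Hence $\|\1_y\gamma\1_x\|_{\HS}^2\le C\|\1_y\gamma\1_x\|$, and we may assume that $|x-y|\ge3$. Since $h$ is invertible,~\eqref{eq:SCF} gives
$$\1_y\gamma\1_x=-\frac1{2\pi}\int_\R\1_yG(i\eta)\1_x\,d\eta.$$
Let $\xi$ be a cut-off function equal to $1$ on $Q+y$ and to $0$ on $Q+x$. For $|\eta|\ge1$ we have $\|G(i\eta)\|\le|\eta|^{-1}$ and $\|\nabla G(i\eta)\|\le C|\eta|^{-1/2}$, so that
$$\|\1_yG(i\eta)\1_x\|=\|\1_yG(i\eta)[h,\xi]G(i\eta)\1_x\|\le C|\eta|^{-3/2}.$$
If $\Gamma\le1$, we split the integral at $|\eta|=\Gamma^{-2/3}$ and obtain $\|\1_y\gamma\1_x\|\le C\Gamma^{1/3}$. This bound is obvious if $\Gamma>1$. Thus~\eqref{eq:loc2} follows from~\eqref{eq:loc1} with $s=1/3$.
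\end{proof}

\section{Failure of localization in the reduced Hartree-Fock model}\label{sec:rHF}

In this section we work directly in infinite volume, in the stationary setting of~\cite{CLL}. The randomness is arbitrary, and the Coulomb case $m=0$ is allowed.

\subsection{Presentation of the model}

The group $\Z^d$ acts ergodically on a probability space. We denote by $L^p_s$ and $H^1_s$ the spaces of stationary functions, and we write $\langle f\rangle=\EE\int_Qf$. The trace per unit volume of an ergodic operator is $\trv(A)=\EE\,\tr(\1_0A\1_0)$, and we set
$$\nv A^2=\trv(A^*A)=\EE\|A\1_0\|_{\HS}^2.$$
We recall that $\trv$ is cyclic. In particular $\nv A=\nv{A^*}$, and $\nv{BA}$ and $\nv{AB}$ are at most $\nv A$ times the essential supremum of $\|B\|$, see~\cite{BGKS,CLL}.

For $m>0$, the Yukawa energy per unit volume of a stationary charge $g$ is
$$D_m(g,g)=|S^{d-1}|\,\big\|(-\Delta_s+m^2)^{-1/2}g\big\|_{L^2_s}^2,$$
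where $\Delta_s$ is the Laplacian on $L^2_s$. The Coulomb energy $D_0(g,g)$ of a neutral $g$ is the increasing limit of $D_m(g,g)$ as $m\to0$. We refer to~\cite[Section~3]{CLL} for these definitions.

We consider a one-parameter family of nuclear densities
$$\mu_Z=\mu+Z\nu,\qquad\mu,\nu\in L^\infty_s\ \text{real-valued},\qquad\langle\nu\rangle\ne0.$$
For instance, $\mu=0$ corresponds to multiplying all the nuclear charges by $Z$. For $m>0$, the choice $\nu=1$ only adds a constant to the potential, so it amounts to varying the electronic density with the nuclei fixed. The rHF energy is
$$\boxed{I(Z)=\inf\Big\{\frac12\trv(-\Delta\gamma)+\frac12D_m(\rho_\gamma-\mu_Z,\rho_\gamma-\mu_Z)\Big\}\in[0,+\infty],}$$
where the infimum is over ergodic operators $0\le\gamma\le1$ with $\trv(\gamma)=\langle\mu_Z\rangle$. The functional is jointly convex in $(\gamma,Z)$ and the constraint is affine, so $I$ is convex.

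We call $h=-\frac12\Delta+V-\eF$ a \emph{mean-field operator} for $\mu_Z$ if $I(Z)<\infty$, $V\in L^\infty_s$ and, for some minimizer $\gamma$,
\begin{equation}\label{eq:rSCF}
\begin{cases}
\1_{(-\infty,0)}(h)\le\gamma\le\1_{(-\infty,0]}(h),\\[1mm]
(-\Delta+m^2)V=|S^{d-1}|\,(\rho_\gamma-\mu_Z).
\end{cases}
\end{equation}
When $m>0$ and $\mu_Z\ge0$, such an operator exists by~\cite[Section~4.4]{CLL}. When $m=0$ we do not address its existence, and our result applies to any such operator. As before, $G(z)=(h-z)^{-1}$.

\subsection{Divergence of the fractional moments}

\begin{theorem}[Failure of the fractional moment criterion]\label{thm:rHF}
Let $d\le3$ and $m\ge0$. For Lebesgue-almost every $Z$, every mean-field operator for $\mu_Z$ satisfies
\begin{equation}\label{eq:div}
\boxed{\sup_{0<|\eta|\le1}\ \sum_{k\in\Z^d}(1+|k|^2)\;\EE\,\|\1_k\,G(i\eta)\,\1_0\|^s=+\infty\qquad\text{for all }\ \frac d{d+2}<s<1.}
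\end{equation}
\end{theorem}

The exceptional values of $Z$ cannot be removed, since they include the band insulators. In the Hartree-Fock model, by contrast, the analogue of the left side of~\eqref{eq:div} is bounded uniformly in the volume under the assumptions of Theorem~\ref{thm:loc}.

The idea of the proof is the following. If the left side of~\eqref{eq:div} is finite, the states close to the Fermi level live on a set of small density. When $Z$ increases by $t$, the additional electrons must go to this set. But the change of density is $O(t)$ in $H^{-1}$, and it cannot concentrate in this way.

\begin{proof}
A convex function has a second order Taylor expansion at almost every point of the interval on which it is finite. We may therefore assume that
\begin{equation}\label{eq:second}
I(Z+t)+I(Z-t)-2I(Z)\le Ct^2\qquad\text{for all small }t>0.
\end{equation}
Let $h$ and $\gamma$ satisfy~\eqref{eq:rSCF}. We argue by contradiction and assume that the left side of~\eqref{eq:div} is finite for some $s\in(d/(d+2),1)$. The constants may depend on $h$ and $s$, but not on the parameters $t$ and $\Sigma$ introduced below.

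\step{1}{Bounds in the Hilbert-Schmidt norm.}
Let $b=1+\|V-\eF\|_{L^\infty}$. The kernel of $G(-b)$ is dominated by that of $(-\frac12\Delta+1)^{-1}$. Since $d\le3$, this gives $\|\1_jG(-b)\1_0\|_{\HS}\le Ce^{-|j|}$. The resolvent identity $G(i\eta)=G(-b)+(b+i\eta)G(i\eta)G(-b)$ then implies, for $0<|\eta|\le1$, that $\|G(i\eta)\1_0\|_{\HS}\le C/|\eta|$ and
$$\|\1_kG(i\eta)\1_0\|_{\HS}\le Ce^{-|k|}+C\sum_je^{-|j|}\,\|\1_kG(i\eta)\1_j\|.$$
By stationarity and the subadditivity of $r\mapsto r^s$, we deduce that
\begin{equation}\label{eq:FMHS}
\sum_k(1+|k|^2)\,\EE\|\1_kG(i\eta)\1_0\|_{\HS}^s\le C\qquad\text{for }0<|\eta|\le1.
\end{equation}
The norm $\|G(i\eta)\1_k\|_{\HS}$ increases as $|\eta|$ decreases to $0$. We denote its limit by $\sigma_k$. By monotone convergence, $\EE(\sigma_k^s)\le C$. In particular the kernel of $h$ is trivial almost surely, $\sigma_k=\|h^{-1}\1_k\|_{\HS}$, and $\gamma=\1_{(-\infty,0)}(h)$. We write $\gamma^\perp=1-\gamma$.

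\step{2}{For small $t>0$ there is an ergodic state $\gamma'$ with $\trv(\gamma'-\gamma)=t\langle\nu\rangle$ and
\begin{equation}\label{eq:t2}
\cR+D_m(g,g)\le Ct^2,
\end{equation}
where $g=\rho_{\gamma'}-\rho_\gamma-t\nu$ and
$$\cR=\nv{\sqrt{\gamma'}\,\gamma^\perp|h|^{1/2}}^2+\nv{\sqrt{1-\gamma'}\,\gamma\,|h|^{1/2}}^2.$$}
Let $\gamma'$ be any state of finite energy for $\mu_{Z+t}$, with $t$ of either sign. Then $g$ is neutral, and we claim that
$$D_m(g,\rho_\gamma-\mu_Z)=\langle Vg\rangle.$$
For $m>0$ this is the second equation in~\eqref{eq:rSCF}. For $m=0$, this equation gives
$$Y_{m'}*(\rho_\gamma-\mu_Z)=V-m'^2(-\Delta_s+m'^2)^{-1}V\qquad\text{for }m'>0.$$
The right side is bounded by $2\|V\|_{L^\infty}$. By ergodicity, it converges to $V-\langle V\rangle$ in $L^2_s$ as $m'\to0$, and the claim follows.

Splitting $h$ into its positive and negative parts and using the cyclicity of the trace, we also have
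$$\frac12\trv\big(-\Delta(\gamma'-\gamma)\big)+\big\langle(V-\eF)(\rho_{\gamma'}-\rho_\gamma)\big\rangle=\cR.$$
The energy of $\gamma'$ is therefore equal to
$$I(Z)+t\,\langle(\eF-V)\nu\rangle+\cR+\frac12D_m(g,g).$$
In particular, $I(Z-t)\ge I(Z)-t\langle(\eF-V)\nu\rangle$. We now take $t>0$ and choose $\gamma'$ with energy at most $I(Z+t)+t^2$. Then~\eqref{eq:t2} follows from~\eqref{eq:second}.

\step{3}{A function which vanishes where the resolvent is large.}
Since $s>d/(d+2)$, we can choose $\beta$ such that
$$\frac{1-s}2<\beta<\frac sd.$$
For $\Sigma\ge1$, let $R=\Sigma^\beta$ and let $S$ be the union of the cubes $Q+k$ for which $\sigma_k>\Sigma$. We define
$$f=\min\big(1,\dist(\cdot,S)/R\big),$$
with $f=1$ if $S$ is empty. This function is stationary and $R^{-1}$-Lipschitz. It equals $1$ on $Q$ unless $S$ comes within a distance $R$ of $Q$. By Markov's inequality,
\begin{equation}\label{eq:small1}
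\|1-f\|_{H^1_s}^2\le CR^d\Sigma^{-s}\underset{\Sigma\to\infty}\longrightarrow0.
\end{equation}
We claim that also
\begin{equation}\label{eq:small2}
\nv{|h|^{-1/2}\gamma f\gamma^\perp}^2\le CR^{-2}\Sigma^{1-s}\underset{\Sigma\to\infty}\longrightarrow0.
\end{equation}

To see this, we first estimate the commutator $[G(i\eta),f]$. Let $0<|\eta|\le1$. The operator $\1_k[G(i\eta),f]\1_0$ vanishes when the two cubes are in $S$. Otherwise we have $\|\1_kG(i\eta)\1_0\|_{\HS}\le\min(\Sigma,C/|\eta|)$. On the product of the two cubes, $|f(x)-f(y)|\le C(1+|k|)/R$. Hence, by~\eqref{eq:FMHS},
$$\nv{[G(i\eta),f]}^2\le CR^{-2}\min\big(\Sigma,|\eta|^{-1}\big)^{2-s}.$$
For $|\eta|\ge1$ we write $[G,f]=\frac12G\big(\nabla\cdot(\nabla f)+(\nabla f)\cdot\nabla\big)G$. We have $\|\nabla G(i\eta)\|\le C|\eta|^{-1/2}$ and, by domination of the kernel,
$$\nv{G(i\eta)}\le C\nv{G(-b-|\eta|)}\le C|\eta|^{d/4-1}.$$
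Thus $\nv{[G(i\eta),f]}^2\le CR^{-2}|\eta|^{d/2-3}$. Altogether,
\begin{equation}\label{eq:comm}
\int_\R\nv{[G(i\eta),f]}^2\,d\eta\le CR^{-2}\Sigma^{1-s}.
\end{equation}
Let now $F=\gamma f\gamma^\perp$, so that $\gamma[G,f]\gamma^\perp=GF-FG$. The formula $\mathfrak m(A\times A')=\nv{\1_A(h)F\1_{A'}(h)}^2$ defines a finite measure on $(-\infty,0)\times(0,\infty)$, namely the joint spectral measure of the left and right multiplications by $h$. For $e<0<e'$ we have
$$\int_\R\left|\frac1{e-i\eta}-\frac1{e'-i\eta}\right|^2d\eta=\frac\pi{|e|}+\frac\pi{e'}.$$
The left side of~\eqref{eq:comm} is therefore at least $\pi\int|e|^{-1}d\mathfrak m=\pi\nv{|h|^{-1/2}F}^2$. This proves~\eqref{eq:small2}.

\step{4}{Conclusion.}
We split the additional charge as
\begin{equation}\label{eq:split}
t\langle\nu\rangle=\big\langle(1-f)(g+t\nu)\big\rangle+\trv\big(f(\gamma'-\gamma)\big).
\end{equation}
We have $D_{m+1}(g,g)\le D_m(g,g)$. The Cauchy-Schwarz inequality, applied after mollifying $g$, gives $|\langle(1-f)g\rangle|\le C\|1-f\|_{H^1_s}D_m(g,g)^{1/2}$. By~\eqref{eq:t2}, the first term in~\eqref{eq:split} is thus bounded by $Ct\|1-f\|_{H^1_s}$.

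For the second term, we decompose
$$\gamma'-\gamma=A_+-A_--B-B^*,\qquad A_+=\gamma^\perp\gamma'\gamma^\perp,\quad A_-=\gamma(1-\gamma')\gamma,\quad B=\gamma^\perp(1-\gamma')\gamma.$$
The off-diagonal part satisfies
$$|\trv(fB)|\le\nv{|h|^{-1/2}\gamma f\gamma^\perp}\;\nv{B|h|^{1/2}}\le\nv{|h|^{-1/2}\gamma f\gamma^\perp}\,\sqrt\cR.$$
For the diagonal parts, let $\Pi=\1_{[-E,E]}(h)$ with $E=t^{2/3}$. As $0\le A_\pm\le1$, we have $A_\pm\le2\Pi+2(1-\Pi)A_\pm(1-\Pi)$. The trace per unit volume of $(1-\Pi)A_\pm(1-\Pi)$ is at most $\cR/E$. Moreover, $f$ vanishes on $Q$ when $\sigma_0>\Sigma$, and $\|\Pi\1_0\|_{\HS}\le E\sigma_0$. Hence
$$0\le\trv(fA_\pm)\le2E^2\Sigma^2+\frac{2\cR}E\le C\Sigma^2\,t^{4/3}.$$
We insert these bounds in~\eqref{eq:split}, divide by $t$ and let $t\to0$. This gives
$$|\langle\nu\rangle|\le C\Big(\|1-f\|_{H^1_s}+\nv{|h|^{-1/2}\gamma f\gamma^\perp}\Big).$$
By~\eqref{eq:small1} and~\eqref{eq:small2}, the right side tends to $0$ as $\Sigma\to\infty$. This contradicts $\langle\nu\rangle\ne0$ and ends the proof.
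\end{proof}

\addcontentsline{toc}{section}{Appendix: Proof of Proposition~\ref{prop:nogap}}
\section*{Appendix: Proof of Proposition~\ref{prop:nogap}}

Here the constants may depend on $\ell$, $\eF$ and $\epsilon$, and we may assume that $\epsilon$ is small. Let $E(q)$ be the bottom of the spectrum of $H_q=-\frac12\Delta-q\sum_ku_k$ on $\R^d$. It is continuous and strictly decreasing in $q$, and $E(q_+)=E_0$. Cutting off the periodic ground state, we obtain a bounded normalized function $\psi_q$, supported in $B(x,R)$, with $\|(H_q-E(q))\psi_q\|\le C/R$.

With a probability bounded below, all the charges in $B(x,5R)$ are so close to $q_+$ that, for $R$ large, $\psi=\psi_{q_+}$ satisfies $\langle\psi,h_0\psi\rangle\le-(\eF-E_0)/2$. By~\eqref{eq:SCF} and~\eqref{eq:order} we have $-C\gamma\le h\le h_0+2w*\rho$. Therefore
$$\frac{\eF-E_0}2\le C\langle\psi,\gamma\psi\rangle+2\int(w*\rho)|\psi|^2\le C_R\int e^{-\kappa|y-x|}\rho(y)\,dy,$$
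which proves the first bound.

For the second one, we choose $q$ in the support of the law such that $E(q)=\eF+\epsilon/4$. For $R$ large and with a probability bounded below, the potential of the nuclei differs from that of $H_q$ by at most $\epsilon/8$ on $B(x,4R)$. Then $h_0\ge\epsilon/8$ on functions vanishing outside of this ball. Let $\xi$ be a real Lipschitz function vanishing there too. Since $h\gamma\le0$, we have
$$0\ge\tr(\xi h\gamma\xi)=\tr(h_0\,\xi\gamma\xi)-\frac12\int|\nabla\xi|^2\rho+\iint\xi(y)^2w(y-y')\big(\rho(y)\rho(y')-|\gamma(y,y')|^2\big)\,dy\,dy'.$$
The last term is non-negative, so $\epsilon\int\xi^2\rho\le4\int|\nabla\xi|^2\rho$. We take $\xi(y)=\exp\big(\frac{\sqrt\epsilon}4(4R-|y-x|)_+\big)-1$. It satisfies $|\nabla\xi|^2\le\frac\epsilon8(\xi^2+1)$, and Lemma~\ref{lem:rho} gives
$$\int_{B(x,2R)}\rho\le CR^de^{-\sqrt\epsilon R}.$$
Hence $w*\rho$ tends to $0$ uniformly on $B(x,R)$ as $R\to\infty$. By~\eqref{eq:order},
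$$\|(h-h_0)\psi_q\|^2\le\|h-h_0\|\,\langle\psi_q,(h-h_0)\psi_q\rangle\le C\sup_{B(x,R)}w*\rho.$$
We conclude that $\|h\psi_q\|\le3\epsilon/8+o(1)$, so $B(x,R)$ is $\epsilon$-resonant for $R$ large.\qed

\end{document}
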